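\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{Intrinsic volumes of manifolds with a lower curvature bound.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\eps{\varepsilon}
\def\pt{\partial}
\def\RR{\mathbb{R}}
\def\cd{{\cal D}}
\def\cp{{\cal P}}
\def\cw{{\cal W}}
\def\qed{ Q.E.D. }
\newcommand\Hess{\operatorname{Hess}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dvol{\,d\mathrm{vol}}

\swapnumbers
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\maketitle \setcounter{section}{-1}
\begin{abstract}
Alesker and Petrunin conjectured that the intrinsic volumes of closed Riemannian $n$-manifolds with sectional curvature bounded below are bounded in terms of the diameter, and are continuous under Gromov--Hausdorff convergence without collapse. We prove continuity of all the intrinsic volumes when the limit is smooth, and more generally when it is covered by Perelman's DC charts. We also prove the conjectured bound, with collapse allowed, for $V_{n-4}$ (hence the whole boundedness conjecture for $n\leq 6$), and for all intrinsic volumes under a lower bound on the curvature operator.
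\end{abstract}
\tableofcontents

\section{Introduction.}\setcounter{subsection}{1}
The intrinsic volumes $V_0,\dots,V_n$ are the best known valuations on convex compact subsets of $\RR^n$. They are bounded on the subsets of a given ball, and they are continuous in the Hausdorff metric. By a theorem of Weyl \cite{weyl} they also make sense on Riemannian manifolds, where they are often called Lipschitz--Killing curvatures. They are central to the theory of valuations on manifolds: with respect to the product constructed by Alesker and Fu \cite{alesker-fu}, $V_m$ is proportional to the $m$-th power of $V_1$ (see \cite{alesker-survey}).

Let $M$ be a closed Riemannian $n$-manifold. If $n-m$ is odd then $V_m(M)=0$. If $n-m=2k$ then $V_m(M)$ is the total mass of a signed measure $\Lambda_m(M,\cdot)$ whose density is a polynomial of degree $k$ in the curvature tensor. In a joint project with Petrunin, Alesker conjectured that the two properties above survive when convexity is replaced by a lower curvature bound (\cite{alesker-conj}, Section 3):

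{\bf (B)} If $M$ is connected, with sectional curvature at least $\kappa$ and diameter at most $D$, then $|V_m(M)|\leq C(n,D,\kappa)$.

{\bf (C)} If such manifolds $M_i$ converge in the Gromov--Hausdorff sense to an $n$-dimensional space $X$, then $V_m(M_i)$ tends to a limit depending on $X$ only. In particular the limit is $V_m(X)$ if $X$ is a smooth manifold.

Both conjectures are known for three of the intrinsic volumes. For the volume $V_n$ they follow from the Bishop inequality and \cite{bgp}. For the Euler characteristic $V_0$ they follow from Gromov's bound on Betti numbers \cite{gromov} and Perelman's stability theorem \cite{kapovitch}. For the total scalar curvature $V_{n-2}$, (B) is due to Petrunin \cite{petrunin} (see \cite{li} for a recent extension to singular manifolds) and (C) is due to Lebedeva and Petrunin \cite{lebedeva-petrunin}. Convergence theorems for piecewise flat approximations, under hypotheses of a different kind, go back to \cite{cms}.

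In these three cases either the integral is a topological invariant or the integrand is at most linear in the curvature. As far as we know, no other intrinsic volume has been treated, even for smooth $X$. There are two difficulties. The curvature tensors of $M_i$ are bounded only in $L^1$, and their weak convergence, proved in \cite{lebedeva-petrunin}, does not by itself control polynomials in them. Moreover for $k\geq 3$ the density of $\Lambda_m$ can be negative when the sectional curvature is positive \cite{geroch}.

Our first result settles (C) for smooth limits, in all dimensions and degrees.

\begin{theorem}\label{smooth}
Let $M_i$ be closed connected Riemannian $n$-manifolds with a uniform lower bound on sectional curvature, converging in the Gromov--Hausdorff sense to a closed Riemannian $n$-manifold $X$. Then $V_m(M_i)\to V_m(X)$ for every $m$.
\end{theorem}

It is a special case of a local statement in which the limit may be singular. A {\itshape smoothing} of an $n$-dimensional Alexandrov space $X$ is a sequence of complete Riemannian $n$-manifolds with a uniform lower bound on sectional curvature which converges to $X$ in the pointed Gromov--Hausdorff sense. Following Perelman \cite{perelman-dc}, denote by $X^*$ the set of points of $X$ at which there are $n+1$ directions with pairwise angles greater than $\pi/2$. This set is open and dense. It contains every point with Euclidean tangent cone, and many singular points as well, for instance conical points of a surface with total angle greater than $3\pi/2$.

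\begin{theorem}\label{main}
Let $X$ be an $n$-dimensional Alexandrov space admitting a smoothing, and let $m=n-2k\geq 0$. There is a signed Radon measure $\Lambda_m(X,\cdot)$ on $X^*$ with the following property. For every smoothing $M_i$ of $X$, the total variations of the measures $\Lambda_m(M_i,\cdot)$ are bounded over compact subsets of $X^*$, and $\Lambda_m(M_i,\cdot)\to\Lambda_m(X,\cdot)$ weakly on $X^*$.

In particular (C) holds for all $m$ whenever $X^*=X$.
\end{theorem}

Note that the theorem bounds the integral of the {\itshape absolute value} of the Gauss--Bonnet integrand. Our last theorem needs no lower bound on the volume.

\begin{theorem}\label{bound}
Let $M$ be a closed Riemannian $n$-manifold with sectional curvature at least $-1$, and let $m=n-2k\geq 1$. Assume either that $k\leq 2$, or that the curvature operator of $M$ is at least $-1$. Then the total variation of $\Lambda_m(M,\cdot)$ on any ball of radius $r\leq 1$ is at most $C(n)r^m$.
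\end{theorem}

\begin{corollary}\label{cor-bound}
Conjecture (B) holds for $V_{n-4}$ in every dimension, and for all $V_m$ if $n\leq 6$. It holds for all $n$ and $m$ if $\kappa$ is a lower bound for the curvature operator. In each of these cases $V_m(M_i)\to 0$ if the $M_i$ collapse, under the same bounds, to a space of dimension less than $m$.
\end{corollary}

We do not prove the conjectures in full. Conjecture (B) remains open for $1\leq m\leq n-6$, and Theorem \ref{main} gives no information over $X\setminus X^*$.

Let us outline the proofs. In Perelman's coordinates the Christoffel symbols are dominated by the Hessian of a convex function. The main step towards Theorem \ref{main} is to show that the whole curvature tensor is dominated, {\itshape pointwise}, by the square of the Hessian of another convex function with a controlled Lipschitz constant (Theorem \ref{domination}). Thus the Gauss equation of a convex hypersurface survives as an inequality, and all the $\Lambda_m$ are bounded by one Monge--Amp\`ere measure. The function is obtained from Brenier's theorem and a minimax argument. The idea of testing a positive closed tensor against a solution of a Monge--Amp\`ere equation is borrowed from Serre's compensated integrability \cite{serre}; compare also \cite{demailly}. Convergence is then proved in the spirit of Bedford and Taylor \cite{bedford-taylor}, with an argument based on the Legendre transform in place of quasi-continuity.

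The proof of Theorem \ref{bound} follows Petrunin's strategy \cite{petrunin} of descending along level sets of distance functions until the Gauss--Bonnet formula applies. The new observation is that these level sets acquire a lower curvature bound after a bounded conformal change.

Section \ref{background} collects notation and known facts. Section \ref{auxiliary} contains two integral formulas and the construction of charts. Theorem \ref{bound} and Corollary \ref{cor-bound} are proved in Section \ref{bounds}. Theorems \ref{smooth} and \ref{main} are proved in Section \ref{construction}, which does not depend on Section \ref{bounds}.

\section{Background.}\label{background}
Subsection \ref{notation} lists notation. Subsection \ref{double} recalls the algebra of double forms, and Subsections \ref{comparison} and \ref{transport} recall what we need from comparison geometry and optimal transport.

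\subsection{Notation.}\label{notation}
Throughout, $n\geq 2$ and $n=2k+m$.

$\bullet$ $B(p,r)$ is an open metric ball. $B_r\subset\RR^n$ is the open Euclidean ball of radius $r$ centered at $0$, and $\beta$ is the Euclidean metric.

$\bullet$ $d_Z$ is the distance function to a closed set or a point $Z$.

$\bullet$ $C$ denotes positive constants which may change from line to line.

$\bullet$ A smoothing comes with Borel Gromov--Hausdorff approximations $\pi_i$ from (larger and larger balls in) $M_i$ to $X$. Measures on $M_i$ are pushed forward by $\pi_i$. Weak convergence on an open set $U\subset X$ is tested on continuous functions with compact support in $U$.

\subsection{Double forms.}\label{double}
A {\itshape double form} of degree $j$ on an $n$-dimensional space $E$ is an element of $\Lambda^jE^*\otimes\Lambda^jE^*$. The product $(\alpha\otimes\gamma)(\alpha'\otimes\gamma')=(\alpha\wedge\alpha')\otimes(\gamma\wedge\gamma')$ makes double forms a commutative algebra. Bilinear forms have degree 1. Algebraic curvature tensors have degree 2, with the sign chosen so that $R(u,v;u,v)$ is the sectional curvature for orthonormal $u,v$. Thus the unit sphere has $R=g^2/2$. For a curvature tensor $T$ we write $T\geq 0$ if $T(u,v;u,v)\geq 0$ for all $u,v$.

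If $\alpha$ is a field of double forms of degree $n$, then $\alpha\dvol$ means that $\alpha$ is evaluated on an orthonormal frame, and $\alpha\,dx$ means that it is evaluated on the coordinate frame. So $\alpha\dvol=(\det g)^{-1/2}\alpha\,dx$. In this notation Weyl's formula reads
\begin{equation}\label{weyl}
d\Lambda_m=\frac{1}{(2\pi)^k\,k!\,m!}\,R^kg^m\dvol .
\end{equation}

A positive definite symmetric form $A$ induces a Euclidean norm $|\cdot|_A$ on double forms, which decreases as $A$ increases. With $C=C(n)$ one has
\begin{equation}\label{norms}
|\alpha\alpha'|_A\leq C|\alpha|_A|\alpha'|_A,\qquad |\alpha|\leq C|\alpha|_A\,A^n\quad\mbox{if }\deg\alpha=n.
\end{equation}
For a curvature tensor $T$ and any $A$-orthonormal basis $e_i$ put
\begin{equation}\label{tau}
\tau(T,A):=\sum_{i<j}T(e_i,e_j;e_i,e_j)=n(n-1)\,\frac{TA^{n-2}}{A^n}.
\end{equation}

\begin{lemma}\label{trace}
Let $T\geq 0$. Then $|T|_A\leq C(n)\,\tau(T,A)$, and $\tau(T,A)$ is a convex function of $A$.
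\end{lemma}
{\bf Proof.} For $A$-orthonormal $u,v$ we have $0\leq T(u,v;u,v)\leq\tau(T,A)$. The first claim follows by polarization. For the second, diagonalize two given forms in one basis $v_i$. On the segment joining them, $\tau=\sum_{i<j}T(v_i,v_j;v_i,v_j)/(a_ia_j)$, where $a_i=A(v_i,v_i)$. The function $1/(ab)$ is convex for $a,b>0$. \qed

We shall use two cones of curvature tensors: $\cp_{\rm sec}=\{T\geq 0\}$, and the cone $\cp_{\rm op}$ of tensors which are positive semi-definite on $\Lambda^2E$. Both are preserved by restriction to subspaces. Both contain all products $AA'$ of positive semi-definite symmetric forms.

\begin{lemma}\label{positivity}
Let either $T\in\cp_{\rm op}$, or $T\in\cp_{\rm sec}$ and $j\leq 2$. Then $T^jA_1\cdots A_{n-2j}\geq 0$ for all positive semi-definite symmetric forms $A_i$.
\end{lemma}
{\bf Proof.} By linearity we may assume that $A_i=\xi_i\otimes\xi_i$ with the $\xi_i$ linearly independent. The product is then a positive multiple of the restriction of $T^j$ to the common kernel of the $\xi_i$. So we may assume $n=2j$. If $T\in\cp_{\rm op}$ then $T$ is a sum of terms $\alpha\otimes\alpha$, and hence so is $T^j$. For $\cp_{\rm sec}$ the cases $j\leq 1$ are trivial. The case $j=2$ is Milnor's theorem on the sign of the Gauss--Bonnet integrand in dimension 4, see \cite{chern}. \qed

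Next we recall three classical formulas (see e.g. \cite{besse} for the first two). A hypersurface $\Sigma$ with second fundamental form $S$ has curvature tensor
\begin{equation}\label{gauss}
R_\Sigma=R|_\Sigma+\tfrac12S^2 .
\end{equation}
The metric $e^{2\psi}g$ has curvature tensor
\begin{equation}\label{conformal}
e^{2\psi}\left(R-g\,(\Hess\psi-d\psi\otimes d\psi+\tfrac12|d\psi|^2g)\right).
\end{equation}
In coordinates, let $\Gamma^a$ be the symmetric form with entries $\Gamma^a_{ij}$, and put $\cd=\sum_{i,j}(dx^i\otimes dx^j)\pt_i\pt_j$. This is the real analogue of $dd^c$, cf. \cite{lagerberg}. For a function $v$, $\cd v$ is the Euclidean Hessian, and
\begin{equation}\label{coordinates}
\Hess v=\cd v-\sum_a\pt_av\,\Gamma^a,\qquad R=-\tfrac12\,\cd g-\tfrac12\sum_{a,b}g_{ab}\Gamma^a\Gamma^b .
\end{equation}

\subsection{Some comparison geometry.}\label{comparison}
We use the Toponogov and Bishop--Gromov theorems freely. By \cite{bgp}, a sequence of pointed complete $n$-manifolds with sectional curvature at least $-1$ subconverges to a finite dimensional Alexandrov space. Unless this space is a point, its blow-ups at any point converge to a metric cone with non-empty base.

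By \cite{gromov}, a closed connected $n$-manifold with sectional curvature at least $-1$ and diameter at most $D$ has $|\chi|\leq C(n,D)$.

The next lemma is obtained by applying the Riemannian convolution of Greene and Wu \cite{greene-wu} to the semiconcave function $d_Z$.

\begin{lemma}\label{smoothing}
Let $M$ be complete with sectional curvature at least $-1$, and let $K$ be a compact set on which $d_Z\geq\rho>0$. There are smooth functions $f_\eps$, converging to $d_Z$ uniformly near $K$ as $\eps\to 0$, with $\Hess f_\eps\leq(1+\coth\rho)g$. If $y_\eps\to y\in K$, then every limit of $-\nabla f_\eps(y_\eps)$ is a convex combination of the initial unit vectors of shortest paths from $y$ to $Z$.
\end{lemma}

\subsection{Some optimal transport.}\label{transport}
If $w$ is a smooth function on a convex domain with $\cd w>0$ and $|\nabla w|\leq L$, then $\nabla w$ is injective, and hence
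\begin{equation}\label{mass}
\int(\cd w)^n\,dx=n!\int\det\cd w\,dx\leq C(n)L^n .
\end{equation}
Denote by $\cw$ the set of smooth functions on $\RR^n$ with $\cd w>0$ and $|\nabla w|\leq 2$. It is convex and translation invariant.

\begin{lemma}\label{brenier}
For every smooth compactly supported probability density $\rho$ on $\RR^n$ there is $w\in\cw$ with $\det\cd w\geq|B_1|\,\rho$.
\end{lemma}
{\bf Proof.} By Brenier's theorem \cite{brenier} there is a convex 1-Lipschitz function $w_0$ whose gradient pushes $\rho\,dx$ to the uniform probability measure on $B_1$. By \cite{mccann}, Theorem 4.4, the absolutely continuous part of its Hessian has determinant $|B_1|\rho$ almost everywhere on $\{\rho>0\}$. The function $\det^{1/n}$ is concave and superadditive on positive semi-definite matrices. So for a mollifier $\eta$ we have
$$(\det\cd(w_0*\eta))^{1/n}\geq(|B_1|\rho)^{1/n}*\eta .$$
The right side tends uniformly to $(|B_1|\rho)^{1/n}$ as $\eta$ concentrates at $0$. Hence $w=w_0*\eta+\sqrt{1+|x|^2}$ works for $\eta$ sufficiently concentrated. \qed

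\section{Auxiliary results.}\label{auxiliary}\setcounter{subsection}{1}\setcounter{theorem}{0}
The first two lemmas of this section are versions of known formulas (cf. \cite{labbi} for the first one; the second is a Chern--Simons transgression). We need only their general shape, which we derive for completeness.

Let $\theta^a$ be a local orthonormal coframe, with connection forms $\omega^{ab}$, curvature forms $\Omega^{ab}$, and covariant exterior derivative $D$. Square brackets will denote the contraction of all upper indices of a wedge product with the sign tensor $\epsilon_{a_1\dots a_n}$. Then $R^kg^m\dvol$ is a constant multiple of $[\Omega^k\theta^m]$. Such brackets are forms twisted by the orientation bundle, so no orientation is needed.

\begin{lemma}\label{variation}
Let $k\geq 1$, let $g=g_s$ be a family of metrics with $\pt_sg_s=h$, and let $\phi$ be a smooth function with compact support. Then
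$$\frac{d}{ds}\int\phi\,R^kg^m\dvol=\int\left(a\,\phi\,R^kg^{m-1}+b\,(\Hess\phi)\,R^{k-1}g^m\right)h\dvol ,$$
where $a,b$ depend on $n,k$ only, and the first term is absent if $m=0$.
\end{lemma}
{\bf Proof.} Let the coframe vary by $\dot\theta^a=\frac12\sum_bh_{ab}\theta^b$. Then
$$\dot\omega^{ab}=\tfrac12\sum_c(\nabla_bh_{ac}-\nabla_ah_{bc})\theta^c,\qquad\dot\Omega=D\dot\omega .$$
The terms with $\dot\theta$ give the first summand. Since $D\Omega=0$ and $D\theta=0$, the terms with $\dot\Omega$ give $k\int\phi\,d[\dot\omega\,\Omega^{k-1}\theta^m]$. By Stokes' theorem this is a constant multiple of
$$\int\sum_b(d\phi\otimes\theta^b)(\nabla_bh)\,R^{k-1}g^m\dvol .$$
Integrate by parts once more. The Bianchi identity says that $\sum_b(1\otimes\theta^b)\nabla_bR=0$, so only the derivative of $d\phi$ remains. \qed

\begin{lemma}\label{slicing}
Let $k,m\geq 1$. Let $f$ be a smooth function without critical points on the compact set $W=\{t_1\leq f\leq t_2\}$, and let $S$ be the second fundamental form of $\Sigma_t=\{f=t\}$. Then
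\begin{align*}
\int_WR^kg^m\dvol=&\sum_{j<k}a_j\left(\int_{\Sigma_{t_2}}-\int_{\Sigma_{t_1}}\right)R^jS^{2k-1-2j}g^m\dvol\\
&+\sum_{j\leq k}b_j\int_{t_1}^{t_2}dt\int_{\Sigma_t}|\nabla f|^{-1}R^jS^{2k-2j}g^{m-1}\dvol .
\end{align*}
On the right all forms are restricted to the level sets, and $a_j,b_j$ depend on $n,k$ only.
\end{lemma}
{\bf Proof.} Take $\theta^n=df/|\nabla f|$. Let $\alpha^{an}=-\alpha^{na}=\omega^{an}$, and let the other entries of $\alpha$ vanish. Consider the connections $\omega-s\alpha$, $0\leq s\leq 1$, with curvatures $\Omega_s$ and covariant derivatives $D_s$. Then
$$\frac{d}{ds}[\Omega_s^k\theta^m]=-k\,d[\alpha\,\Omega_s^{k-1}\theta^m]\pm km\,[\alpha\,\Omega_s^{k-1}(D_s\theta)\,\theta^{m-1}].$$
In both brackets on the right the index $n$ is carried by $\alpha$. For $a,b<n$ we have
$$\Omega_s^{ab}=\Omega^{ab}+(2s-s^2)\,\omega^{an}\wedge\omega^{bn},\qquad D_s\theta^a=-s\,\omega^{an}\wedge\theta^n .$$
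Moreover $\Omega_1^{an}=0$, so in $[\Omega_1^k\theta^m]$ the index $n$ is carried by $\theta^n$.

Integrate over $s$ and over $W$. The exact term gives the boundary integrals. Every other term is divisible by $\theta^n$, so its remaining factors may be restricted to the level sets. There $\omega^{an}=\pm S(e_a,\cdot)$, and the formula follows. \qed

We turn to coordinates near points of $X^*$. They are those of \cite{perelman-dc}, lifted to the smoothing.

\begin{definition}\label{tame}
Let $\sigma\colon B_4\to M$ be a smooth chart of a Riemannian manifold. Denote by $g$ the metric in this chart, and by $d(x,y)$ the distance in $M$ between $\sigma(x)$ and $\sigma(y)$. The chart is {\itshape $L$-tame} if there is a smooth convex function $u$ on $B_4$ such that

(T1) $L^{-1}\beta\leq g\leq L\beta$ and $|\nabla u|\leq L$;

(T2) $-\cd u\leq\Gamma^a\leq\cd u$ for all $a$;

(T3) $|d(x,y)^2-g_x(y-x,y-x)|\leq|y-x|\,\langle\nabla u(y)-\nabla u(x),y-x\rangle$ for all $x,y$.

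\noindent Here gradients, norms and scalar products are Euclidean.
\end{definition}

\begin{lemma}\label{charts}
Let $p\in X^*$. There are $L$ and a homeomorphism $\sigma$ of $B_4$ onto an open subset of $X$, with $\sigma(0)=p$, having the following property. For every smoothing $M_i$ of $X$ with sectional curvature at least $-1$ there are, for large $i$, $L$-tame charts $\sigma_i\colon B_4\to M_i$ converging uniformly to $\sigma$.
\end{lemma}
{\bf Proof.} Constants in this proof depend on $X$ and $p$ only. Choose points $q_0,\dots,q_n\ne p$ such that all the hyperbolic comparison angles $\tilde\angle q_jpq_l$, $j\neq l$, exceed $\pi/2$. Lift $p$ and the $q_j$ to points $p_i$ and $q_{j,i}$ of $M_i$. Apply Lemma \ref{smoothing} to the distance functions from the $q_{j,i}$, with uniform error less than $1/i$, and subtract constants. By Toponogov's theorem we get, on a ball $B(p_i,r)$ of fixed radius, smooth functions $f_0,\dots,f_n$ vanishing at $p_i$ and satisfying
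$$\Hess f_j\leq\lambda g,\qquad|\nabla f_j|\leq 2,\qquad\langle\nabla f_j,\nabla f_l\rangle\leq-1/C\quad(j\neq l),$$
with $\lambda$ a constant.

A non-trivial linear relation among pairwise obtuse vectors has all its coefficients non-zero and of one sign. The set of $(n+1)$-tuples of vectors in $\RR^n$ obeying the last two inequalities is compact. Hence $F_i=(f_1,\dots,f_n)$ satisfies $\|dF_i^{\pm1}\|\leq C$, and
\begin{equation}\label{relation}
-df_0=\sum_{a=1}^nc_a\,df_a\quad\mbox{with}\quad 1/C\leq c_a\leq C .
\end{equation}

Lifting radial segments gives a smooth right inverse $\sigma_i$ of $F_i$ on a fixed ball $B_\rho$, with $\sigma_i(0)=p_i$. It is a chart in which $C^{-1}\beta\leq g\leq C\beta$. Consequently, for a fixed $\rho'<\rho$, shortest paths between points of $\sigma_i(B_{\rho'})$ stay in $\sigma_i(B_\rho)$, and $\sigma_i(B_{\rho'})$ contains a ball $B(p_i,r')$ of fixed radius. So $F_i$ is uniformly bi-Lipschitz on $B(p_i,r')$. The limit $F=(d_{q_a}-d_{q_a}(p))_{a=1}^n$ is then bi-Lipschitz on $B(p,r')$. On a smaller fixed ball $B_{\rho''}$ the maps $\sigma_i$ converge to $\sigma=F^{-1}$, which does not depend on the smoothing.

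Put $A_j=\lambda g-\Hess f_j\geq 0$ and $u_0=-f_0\circ\sigma_i$. By (\ref{relation}), $\pt_au_0=c_a$. By (\ref{coordinates}), $\Gamma^a=-\Hess f_a=A_a-\lambda g$, and
$$\cd u_0=-\Hess f_0+\sum_ac_a\Gamma^a\geq\sum_ac_aA_a-C\beta .$$
Hence $u_1=u_0+C|x|^2$ satisfies $\cd u_1\geq\beta$ and $\pm\Gamma^a\leq C\,\cd u_1$.

Let $\gamma\colon[0,1]\to B_\rho$ be a shortest geodesic from $x$ to $y$, where $x,y\in B_{\rho''}$. Put
$$z=\gamma'(0)-(y-x),\qquad E=\langle\nabla u_1(y)-\nabla u_1(x),y-x\rangle\geq|y-x|^2 .$$
The Hessian bound gives $f_j(y)-f_j(x)\leq df_j(\gamma'(0))+CE$. For $j=a\geq 1$ this says that $z_a\geq-CE$. For $j=0$ it says that
$$\sum_ac_a(x)z_a\leq u_0(y)-u_0(x)-\langle\nabla u_0(x),y-x\rangle+CE\leq CE .$$
Together these give $|z|\leq CE$. Since $d(x,y)^2=g_x(\gamma'(0),\gamma'(0))$ and $|\gamma'(0)|\leq C|y-x|$, the left side of (T3) is at most $C|y-x|E$. It remains to dilate $B_{\rho''}$ to $B_4$ and to take for $u$ a large fixed multiple of $u_1$. \qed

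\section{Bounds in the presence of collapse.}\label{bounds}\setcounter{subsection}{1}\setcounter{theorem}{0}
In this section either $\cp=\cp_{\rm op}$, or $\cp=\cp_{\rm sec}$ and $k\leq 2$. Call a closed, possibly disconnected, Riemannian manifold {\itshape admissible} if $T:=R+g^2/2$ belongs to $\cp$ everywhere. Put
$$\mu_k=(T+g^2)^kg^m\dvol .$$
By Lemma \ref{positivity}, $\mu_k$ dominates each of the non-negative measures $T^jg^{n-2j}\dvol$ with $j\leq k$, and it dominates $|R^kg^m|\dvol$. For $r\leq 1$ the metric $r^{-2}g$ is again admissible, and its measure $\mu_k'$ satisfies
\begin{equation}\label{scaling}
r^m\mu_k'=(R+\tfrac32r^{-2}g^2)^kg^m\dvol\geq\mu_k .
\end{equation}
Theorem \ref{bound} is contained in part (2) of the next proposition.

\begin{proposition}\label{induction}
Let $M$ be admissible, of dimension $n=2k+m$.

(1) If $m\geq 0$ and $M$ is covered by $N$ unit balls, then $\mu_k(M)\leq C(n,N)$.

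(2) If $m\geq 1$, then $\mu_k(B(p,r))\leq C(n)r^m$ for all $p\in M$ and $r\leq 1$.
\end{proposition}

Fix an absolute constant $0<\delta<1$ with the following property: if a triangle in the hyperbolic plane has two sides of length at least 1 with sum at most $6+\delta$, and the third side has length at least 6, then the angle between the first two sides exceeds $\pi-0.01$. Call the annulus $\{2r\leq d_x\leq 3r\}$, $r\leq 1$, {\itshape good} if for every $y\in B(x,5r)$ there is a point $z$ with
$$d(x,z)\geq 6r,\qquad d(x,y)+d(y,z)\leq(6+\delta)r .$$

\begin{lemma}\label{covering}
In a complete $n$-manifold with sectional curvature at least $-1$, every unit ball is covered by at most $N(n)$ good annuli together with finitely many balls whose radii add up to at most $1/2$.
\end{lemma}
{\bf Proof.} Otherwise there are balls $B(p_i,1)\subset M_i$ for which $i$ annuli do not suffice. We may assume that $(M_i,p_i)\to(X,p)$. If $X$ is a point, then one ball of radius $1/2$ suffices for large $i$.

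Suppose $X$ is not a point. Comparing with the tangent cone at $x\in X$, we find $0<\rho(x)\leq 1$ such that for all $r\leq\rho(x)$ and $y\in B(x,5.5r)$ there is $z$ with
$$d(x,z)\geq(6+\delta/4)r,\qquad d(x,y)+d(y,z)\leq(6+3\delta/4)r .$$
For each fixed such $r$ the corresponding annulus in $M_i$ is good when $i$ is large. Cover the closed unit ball about $p$ by balls $B(x_j,2\rho(x_j))$, $j=1,\dots,J$. Around a lift of $x_j$ take the ball of radius $1/(2J)$, and the annuli with $r=(2/3)^l\rho(x_j)$ for $l=0,1,\dots$, stopping when $2r<1/(2J)$. For large $i$ these sets cover $B(p_i,1)$, and their number is independent of $i$. This is a contradiction. \qed

\begin{lemma}\label{annulus}
Let $k,m\geq 1$. Assume that Proposition \ref{induction} holds for $k-1$ in dimension $n$, and for $k$ in dimension $n-1$. Then every good annulus in an admissible $n$-manifold has $\mu_k$-measure at most $C(n)$.
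\end{lemma}
{\bf Proof.} By (\ref{scaling}) we may assume $r=1$. Let $Z=\{d_x\geq 6\}$. By Toponogov's theorem, at any point with $1<d_x<5$, any shortest paths to $x$ and to $Z$ make an angle greater than $\pi-0.01$. So Lemma \ref{smoothing} gives smooth functions $f,f'$ on $\{1.1\leq d_x\leq 4.9\}$, within $0.01$ of $d_x$ and $d_Z$ respectively, with
$$\Hess f\leq 3g,\quad\Hess f'\leq 3g,\quad 0.9\leq|\nabla f|\leq 1.1,\quad|\nabla f+\nabla f'|\leq 0.1 .$$
Fix $t\in[3/2,7/2]$. Then $\Sigma=\{f=t\}$ is a closed hypersurface, and $2\leq f'\leq 5$ on it. In Steps 1 and 3 all forms are restricted to $\Sigma$.

{\itshape Step 1: a conformal change makes $\Sigma$ admissible.} The second fundamental form is $S=\Hess f/|\nabla f|\leq 4g$. Put $A=4g-S\geq 0$. The function $c=-\langle\nabla f',\nabla f\rangle/|\nabla f|$ takes values in $[0.8,1.2]$. Therefore the intrinsic Hessian of $f'|_\Sigma$ satisfies
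$$\Hess_\Sigma f'=\Hess f'+cS\leq 8g-\tfrac12A .$$
Let $\psi=10f'|_\Sigma$. Then $20\leq\psi\leq 50$, $|d\psi|\leq 1$, and $-\Hess_\Sigma\psi\geq 5A-80g$. By (\ref{gauss}) and (\ref{conformal}), the curvature $\tilde R$ of the metric $\tilde g=e^{2\psi}g$ on $\Sigma$ satisfies
\begin{equation}\label{newcurv}
\tilde R+\tfrac12\tilde g^2=e^{2\psi}\left(T+\tfrac12A^2+gQ\right),
\end{equation}
where
$$Q=\tfrac{15}2g-4A-\Hess_\Sigma\psi+d\psi\otimes d\psi-\tfrac12|d\psi|^2g+\tfrac12e^{2\psi}g\geq A+g .$$
Thus $(\Sigma,\tilde g)$ is admissible.

{\itshape Step 2: $(\Sigma,\tilde g)$ is covered by $C(n)$ unit balls.} Let $y,y'\in\Sigma$ be at distance at most $\eta$ in $M$, with $\eta$ small. Move each point of a shortest path between them until it hits $\Sigma$, along $\nabla f$ if $f<t$ and along $\nabla f'$ if $f>t$. In both cases $f$ approaches $t$ at rate at least $1/2$. By the Hessian bounds, the differential of either flow at time $s\geq 0$ has norm at most $e^{3s}$. Hence the resulting path in $\Sigma$ has length at most $C\eta$, with $C$ absolute. Fix $\eta$ with $e^{50}C\eta<1$. By the Bishop--Gromov inequality $\Sigma$ is covered by $C(n)$ balls of $M$ of radius $\eta$ centered on $\Sigma$, and the claim follows.

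{\itshape Step 3.} We may now apply Proposition \ref{induction}(1) to $(\Sigma,\tilde g)$. By (\ref{newcurv}) it gives
$$\int_\Sigma(T+\tfrac12A^2+gQ)^kg^{m-1}\dvol\leq C(n).$$
Write $Q=A+g+(Q-A-g)$ and expand. All terms are non-negative by Lemma \ref{positivity}, and every $T^jA^lg^{n-1-2j-l}$ with $2j+l\leq 2k$ occurs among them. Since $R=T-g^2/2$ and $S=4g-A$, we obtain
$$\int_\Sigma|R^jS^lg^{n-1-2j-l}|\dvol\leq C(n)\qquad\mbox{for }2j+l\leq 2k .$$

Now let $W=\{3/2\leq f\leq 7/2\}$; it contains the annulus. Lemma \ref{slicing} gives $|\int_WR^kg^m\dvol|\leq C(n)$. The difference $\mu_k-R^kg^m\dvol$ is a linear combination of the measures $T^jg^{n-2j}\dvol$ with $j<k$. These are bounded on $W$ by the case $k-1$. \qed

\medskip
{\bf Proof of Proposition \ref{induction}.} For $k=0$ this is the Bishop inequality. We use induction on $k$ and, for fixed $k$, on $m$.

Let $m=0$. There are at most $N$ components, each of diameter at most $2N$. So $\int R^k\dvol$ is bounded by the Gauss--Bonnet formula and Gromov's theorem. The remaining terms of $\mu_k$ are bounded by the case $k-1$.

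Let $m\geq 1$. It is enough to prove (2). Put
$$K=\sup\{r^{-m}\mu_k(B(p,r))\,|\,p\in M,\ 0<r\leq 1\}.$$
This is finite because $M$ is smooth and compact. Apply Lemmas \ref{covering} and \ref{annulus} to the metric $r^{-2}g$, and use (\ref{scaling}). We get points $x_j$ and radii $r_j$ with $\sum r_j\leq 1/2$ such that
$$\mu_k(B(p,r))\leq C(n)r^m+\sum_j\mu_k(B(x_j,rr_j))\leq r^m\Big(C(n)+K\sum_jr_j^m\Big).$$
Hence $K\leq C(n)+K/2$. \qed

\medskip
{\bf Proof of Corollary \ref{cor-bound}.} Rescale so that $\kappa\geq-1$. The case $m=0$ is Gromov's theorem. For $m\geq 1$ cover $M$ by a bounded number of unit balls and use Theorem \ref{bound}; note that $k\leq 2$ if $n\leq 6$. Finally, a compact Alexandrov space of dimension $l$ is covered by $Cr^{-l}$ balls of radius $r$. So if $M_i$ converges to such a space, then $\limsup|V_m(M_i)|\leq Cr^{m-l}$ for all small $r$. \qed

\section{Construction of the limit measures.}\label{construction}\setcounter{subsection}{1}\setcounter{theorem}{0}
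In this section all charts are $L$-tame charts of manifolds with sectional curvature at least $-1$. Constants depend on $n$ and $L$ only, unless stated otherwise. We begin with the main estimate.

\begin{theorem}\label{domination}
For every such chart there is $w\in\cw$ such that $|R|_{\cd w+\beta}\leq C$ at every point of $\bar B_2$.
\end{theorem}
{\bf Proof.} Put $T=R+g^2$, so that $T\geq g^2/2$.

{\itshape Step 1.} We claim that
\begin{equation}\label{linear}
\int_{B_3}T\,(\cd w)^{n-2}\,dx\leq C\qquad\mbox{for all }w\in\cw .
\end{equation}
Fix a smooth function $\zeta\geq 0$ with compact support in $B_4$, equal to 1 on $B_3$. The integrand is non-negative, so it suffices to bound $\int\zeta\,T(\cd w)^{n-2}dx$. Substitute (\ref{coordinates}). The form $(\cd w)^{n-2}$ is annihilated by $\sum_i(dx^i\otimes 1)\pt_i$ and by $\sum_j(1\otimes dx^j)\pt_j$. So two integrations by parts give
$$\int\zeta\,T(\cd w)^{n-2}dx=\int\Big(-\tfrac12\,g\,\cd\zeta-\tfrac12\,\zeta\sum_{a,b}g_{ab}\Gamma^a\Gamma^b+\zeta g^2\Big)(\cd w)^{n-2}dx .$$
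Let $A=\cd(u+w+|x|^2/2)$. By (T1) and (T2) every factor on the right has bounded $A$-norm. Thus (\ref{linear}) follows from (\ref{norms}) and (\ref{mass}).

{\itshape Step 2.} Put
$$c=\inf_{w\in\cw}\ \max_{\bar B_2}\ \tau(T,\cd w).$$
Consider the continuous functions on $\bar B_2$ which are at least $\tau(T,\cd w)$ for some $w\in\cw$. By Lemma \ref{trace} they form a convex set. It is disjoint from the open convex set of functions with maximum less than $c$. By the Hahn--Banach theorem there is a probability measure $\nu$ on $\bar B_2$ such that
\begin{equation}\label{separation}
\int\tau(T,\cd w)\,d\nu\geq c\qquad\mbox{for all }w\in\cw .
\end{equation}
Since $T$ is continuous and $T\geq g^2/2$, there is $0<\eps<1$ such that $T(x)\leq 2T(x+y)$ for $x\in\bar B_2$ and $|y|\leq\eps$. (This $\eps$ depends on the metric, but it will not enter the estimate.) Apply (\ref{separation}) to the translates $w(\cdot+y)$, and average over $y$ against a mollifier $\eta$ supported in $B_\eps$. We get
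$$c\leq 2\int\tau(T,\cd w)\,\rho\,dx\qquad\mbox{for all }w\in\cw ,$$
where $\rho=\nu*\eta$ is a smooth probability density supported in $B_3$.

Now take for $w$ the function which Lemma \ref{brenier} associates with $\rho$. By (\ref{tau}) and (\ref{linear}),
$$c\leq C\int\frac{T(\cd w)^{n-2}}{\det\cd w}\,\rho\,dx\leq C\int_{B_3}T(\cd w)^{n-2}dx\leq C .$$
Hence some $w\in\cw$ has $\tau(T,\cd w)\leq C$ on $\bar B_2$. By Lemma \ref{trace}, $|T|_{\cd w}\leq C$ there. Since $|g^2|_\beta\leq C$, the theorem follows. \qed

\begin{corollary}\label{total}
In every such chart the total variation of $\Lambda_m$ on $B_2$ is at most $C$.
\end{corollary}
{\bf Proof.} By Theorem \ref{domination} and (\ref{norms}), $|R^kg^m|\leq C(\cd w+\beta)^n$ on $B_2$. Apply (\ref{mass}). \qed

\medskip
Next consider two sequences of $L$-tame charts, with data $(g_i,d_i,u_i)$ and $(g_i',d_i',u_i')$ as in Definition \ref{tame}. Assume that
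\begin{equation}\label{close}
\eps_i:=\sup_{B_4\times B_4}|d_i^2-d_i'^{\,2}|\to 0 ,
\end{equation}
and put $h_i=g_i'-g_i$. In general $h_i$ does not tend to zero uniformly. The following lemma shows that it is small in the sense needed for Lemma \ref{variation}.

\begin{lemma}\label{legendre}
Let $v_i$ be smooth functions on $\bar B_2$ with uniformly bounded gradients, such that $A_i:=\cd v_i\geq\cd u_i+\cd u_i'+\beta$. Then
$$\int_{B_1}|h_i|_{A_i}\,A_i^n\,dx\to 0 .$$
\end{lemma}
{\bf Proof.} For $t\in\RR^n$ let $x_i(t)$ be the point of $\bar B_2$ where $\langle t,x\rangle-v_i(x)$ is maximal. The map $x_i$ is the gradient of a convex function. It is 1-Lipschitz because $A_i\geq\beta$. So its derivative $P_i$ is a symmetric matrix with $0\leq P_i\leq 1$ almost everywhere. If $x_i(t)\in B_2$ then $t=\nabla v_i(x_i(t))$ and $P_i(t)=A_i(x_i(t))^{-1}$.

Put $H_i(t)=h_i(x_i(t))$ if $x_i(t)\in B_1$, and $H_i(t)=0$ otherwise. These matrices are uniformly bounded, and they vanish outside a fixed ball $B$. After the change of variables $t=\nabla v_i(x)$ we have to show that
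\begin{equation}\label{goal}
\int_B\|P_i^{1/2}H_iP_i^{1/2}\|\,dt\to 0 ,
\end{equation}
where $\|\cdot\|$ is the Hilbert--Schmidt norm. It suffices to prove this along a subsequence of any given subsequence. So we may assume that $x_i\to x_\infty$ locally uniformly. Then $P_i$ converges weak-$*$ in $L^\infty$ to the derivative $P$ of $x_\infty$. Let $\Pi(t)$ be the orthogonal projection onto the range of $P(t)$.

First consider the kernel of $P$. By weak convergence,
\begin{equation}\label{kernel}
\int_B\|(1-\Pi)P_i^{1/2}\|^2dt=\int_B\tr((1-\Pi)P_i)\,dt\to\int_B\tr((1-\Pi)P)\,dt=0 .
\end{equation}

Next consider the range of $P$. Let $t$ be a point of differentiability of $x_\infty$, let $|\xi|=1$, and let $0<s<1$. Put $x=x_i(t)$ and $y=x_i(t+s\xi)$. If $x\in B_1$ then $y\in B_2$, and
$$\langle\nabla(u_i+u_i')(y)-\nabla(u_i+u_i')(x),y-x\rangle\leq\langle s\xi,y-x\rangle\leq s^2 .$$
Applying (T3) to both charts we get
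$$|H_i(t)(y-x,y-x)|\leq s^3+\eps_i ,$$
which holds trivially if $x\notin B_1$. Divide by $s^2$ and let $i\to\infty$:
$$\limsup_{i\to\infty}|H_i(t)(P\xi,P\xi)|\leq s+C\left|\frac{x_\infty(t+s\xi)-x_\infty(t)}{s}-P(t)\xi\right| .$$
The right side tends to zero with $s$. Thus $\Pi H_i\Pi\to 0$ almost everywhere, and hence in $L^1(B)$. Finally
$$\|P_i^{1/2}H_iP_i^{1/2}\|\leq\|\Pi H_i\Pi\|+C\|(1-\Pi)P_i^{1/2}\| ,$$
so (\ref{goal}) follows from (\ref{kernel}). \qed

\begin{proposition}\label{difference}
Assume (\ref{close}). Then for every continuous function $\phi$ with compact support in $B_1$,
$$\int\phi\,d\Lambda_m(g_i')-\int\phi\,d\Lambda_m(g_i)\to 0 .$$
\end{proposition}
{\bf Proof.} By Corollary \ref{total} we may assume that $\phi$ is smooth. Constants may now depend on $\phi$. Let $w_i,w_i'$ be the functions given by Theorem \ref{domination} for the two charts. Put
$$v_i=u_i+u_i'+w_i+w_i'+|x|^2/2,\qquad A_i=\cd v_i .$$
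We drop the index $i$. On $B_2$ the forms $g,g',\Gamma^a,\Gamma'^a,R,R'$ all have $A$-norm at most $C$. By (\ref{coordinates}) the same is true of $\cd g$ and $\cd g'$.

Consider the metrics $g_s=(1-s)g+sg'$, $0\leq s\leq 1$. They need not have a uniform lower curvature bound, but they inherit these estimates. Indeed $L^{-1}\beta\leq g_s\leq L\beta$. The Christoffel symbols of the first kind are linear in the metric, so
$$\Gamma_s^a=\sum_{b,l}g_s^{al}\left((1-s)\,g_{lb}\Gamma^b+s\,g'_{lb}\Gamma'^b\right)$$
has bounded $A$-norm. The form $\cd g_s$ is linear in the metric too. Using (\ref{coordinates}) again we conclude that
$$|R_s|_A\leq C,\qquad|\Hess_{g_s}\phi|_A\leq C .$$
Now Lemma \ref{variation} and (\ref{norms}) give
$$\left|\frac{d}{ds}\int\phi\,d\Lambda_m(g_s)\right|\leq C\int_{B_1}|h|_A\,A^n\,dx .$$
(For $k=0$ the derivative is a constant multiple of $\int\phi\,g_s^{n-1}h\dvol$, and the same bound holds.) Integrate over $s$ and apply Lemma \ref{legendre}. \qed

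\medskip
{\bf Proof of Theorem \ref{main}.} Let $M_i$ and $M_i'$ be two smoothings of $X$. After rescaling, both have sectional curvature at least $-1$. Let $p\in X^*$, and let $\sigma,\sigma_i,\sigma_i'$ be given by Lemma \ref{charts}. In these charts both $d_i$ and $d_i'$ converge uniformly to the distance of $X$, so (\ref{close}) holds.

If $K\subset\sigma(B_1)$ is compact then $\pi_i^{-1}(K)\subset\sigma_i(B_1)$ for large $i$, by (T1). So Corollary \ref{total} bounds the total variation of $\Lambda_m(M_i,\cdot)$ over $K$. Since $\pi_i\circ\sigma_i\to\sigma$ uniformly, it also shows that for continuous $\phi$ supported in $K$
$$\int_{M_i}\phi\circ\pi_i\,d\Lambda_m-\int_{B_1}\phi\circ\sigma\,d\Lambda_m(g_i)\to 0 .$$
Proposition \ref{difference}, applied to two arbitrary subsequences of $M_i$, shows that these integrals form a Cauchy sequence. Applied to $M_i$ and $M_i'$, it shows that the limit does not depend on the smoothing.

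The sets $\sigma(B_1)$ cover $X^*$. By a partition of unity the limit exists for every continuous $\phi$ with compact support in $X^*$, and it defines a signed Radon measure there. If $X$ is compact and $X^*=X$, take $\phi\equiv 1$ to obtain (C). \qed

\medskip
{\bf Proof of Theorem \ref{smooth}.} Here $X^*=X$, and the constant sequence is a smoothing of $X$. Hence the measure $\Lambda_m(X,\cdot)$ of Theorem \ref{main} is the one given by (\ref{weyl}). If $n-m$ is odd, both sides vanish. \qed

\begin{thebibliography}{99}
\bibitem{alesker-survey} Alesker, S.; Theory of valuations on manifolds: a survey. Geom. Funct. Anal. 17 (2007), 1321--1341.
\bibitem{alesker-conj} Alesker, S.; Some conjectures on intrinsic volumes of Riemannian manifolds and Alexandrov spaces. Arnold Math. J. 4 (2018), 1--17. arXiv:1611.09546.
\bibitem{alesker-fu} Alesker, S.; Fu, J.H.G.; Theory of valuations on manifolds, III. Multiplicative structure in the general case. Trans. Amer. Math. Soc. 360 (2008), 1951--1981.
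\bibitem{bedford-taylor} Bedford, E.; Taylor, B.A.; A new capacity for plurisubharmonic functions. Acta Math. 149 (1982), 1--40.
\bibitem{besse} Besse, A.L.; Einstein manifolds. Springer, 1987.
\bibitem{brenier} Brenier, Y.; Polar factorization and monotone rearrangement of vector-valued functions. Comm. Pure Appl. Math. 44 (1991), 375--417.
\bibitem{bgp} Burago, Yu.; Gromov, M.; Perelman, G.; A.D. Alexandrov spaces with curvature bounded below. Russian Math. Surveys 47 (1992), no. 2, 1--58.
\bibitem{cms} Cheeger, J.; M\"uller, W.; Schrader, R.; On the curvature of piecewise flat spaces. Comm. Math. Phys. 92 (1984), 405--454.
\bibitem{chern} Chern, S.-S.; On curvature and characteristic classes of a Riemann manifold. Abh. Math. Sem. Univ. Hamburg 20 (1955), 117--126.
\bibitem{demailly} Demailly, J.-P.; A numerical criterion for very ample line bundles. J. Differential Geom. 37 (1993), 323--374.
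\bibitem{geroch} Geroch, R.; Positive sectional curvatures does not imply positive Gauss--Bonnet integrand. Proc. Amer. Math. Soc. 54 (1976), 267--270.
\bibitem{greene-wu} Greene, R.E.; Wu, H.; $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions. Ann. Sci. \'Ecole Norm. Sup. (4) 12 (1979), 47--84.
\bibitem{gromov} Gromov, M.; Curvature, diameter and Betti numbers. Comment. Math. Helv. 56 (1981), 179--195.
\bibitem{kapovitch} Kapovitch, V.; Perelman's stability theorem. Surveys in Differential Geometry XI (2007), 103--136.
\bibitem{labbi} Labbi, M.-L.; Variational properties of the Gauss--Bonnet curvatures. Calc. Var. Partial Differential Equations 32 (2008), 175--189.
\bibitem{lagerberg} Lagerberg, A.; Super currents and tropical geometry. Math. Z. 270 (2012), 1011--1050.
\bibitem{lebedeva-petrunin} Lebedeva, N.; Petrunin, A.; Curvature tensor of smoothable Alexandrov spaces. arXiv:2202.13420.
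\bibitem{li} Li, N.; Bounding curvature measure on manifolds with singularities. arXiv:2606.08887.
\bibitem{mccann} McCann, R.J.; A convexity principle for interacting gases. Adv. Math. 128 (1997), 153--179.
\bibitem{perelman-dc} Perelman, G.; DC structure on Alexandrov space. Preprint, 1994.
\bibitem{petrunin} Petrunin, A.; An upper bound for the curvature integral. St. Petersburg Math. J. 20 (2009), 255--265.
\bibitem{serre} Serre, D.; Divergence-free positive symmetric tensors and fluid dynamics. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.
\bibitem{weyl} Weyl, H.; On the volume of tubes. Amer. J. Math. 61 (1939), 461--472.
\end{thebibliography}
\end{document}
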